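\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemme}{Lemma}
\newtheorem*{coroll}{Corollary}

\newcommand{\bP}{\mathbb{P}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\begin{center}
\Large Invariant measure of the environment and\\
invariance principle for polynomially transient\\
random walks in random environment
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\small
\paragraph{Abstract} Let $G$ be the Green function of a nearest neighbour random walk in an i.i.d.~uniformly elliptic environment on $\Z^d$. We prove that if the moments of $G(0,x)$ decay like a power of $|x|$, however small the exponent, then the walk satisfies a quenched invariance principle with nondegenerate covariance. No symmetry, ballisticity or weak disorder is assumed. As a consequence, the invariance principle holds for simple random walk perturbed by an i.i.d.~drift of arbitrary strength with values in a subspace of codimension three. The proof relies on an invariant measure for the environment viewed from the particle, which is constructed in a first part and whose density has moments of all orders.
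\normalsize

\section*{Introduction}

In dimension $d\geq3$, every random walk in an i.i.d.~uniformly elliptic environment is expected to be transient and to obey a central limit theorem. Both questions are open in general. The central limit theorem has mainly been obtained in three situations. The first is that of small, suitably symmetric perturbations of simple random walk (cf.~\cite{BK,SZ,Baur}). The second is that of ballistic walks, for which regeneration times are available (cf.~\cite{Sznitman,BZ,RAS09}, and \cite{BCR} for the invariant measure when $d\geq4$). The recent preprints \cite{OpenAI} show that directional transience obeys a 0-1 law and implies ballisticity, but they leave aside the fluctuations of walks that are transient in no direction. The third situation is that of environments with a special structure, such as balanced environments \cite{Lawler}.

Dirichlet environments also have a special structure, namely their stability under time reversal. This property gives directional transience \cite{ST} and, for $d\geq3$, moment bounds on the Green function \cite{Sabot11} and an invariant measure for the environment viewed from the particle \cite{Sabot13}. Each of these results requires its own computation with the Dirichlet law. One may ask how much of the theory follows, for a general law, from estimates on the Green function alone.

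We show in this paper that, under uniform ellipticity, any polynomial decay of the Green function is enough. It implies the existence of an absolutely continuous invariant measure (Proposition~\ref{prop:inv}) and the quenched invariance principle (Theorem~\ref{thm:clt}). The exponent may be arbitrarily small, and the proof is the same whether or not the speed vanishes. The central limit problem in dimension $d\geq3$ is thus reduced to a quantitative form of the transience problem.

The hypothesis can be checked at strong disorder. E.~Bolthausen, A.-S.~Sznitman and O.~Zeitouni \cite{BSZ} studied environments in which $k$ coordinates of the walk perform an ordinary random walk, the others being arbitrary. They proved a law of large numbers for $k\geq5$, and central limit theorems under stronger assumptions ($k\geq13$ in the absence of symmetry). Their method uses the cut times of the two-sided projected walk, which do not exist for a centred walk when $k\leq4$. We obtain the quenched invariance principle for all $k\geq3$, that is, as soon as the centred projection is transient. Moreover, the projection need not be independent of the environment: it may be a martingale.

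The proof combines the Efron--Stein inequality with an energy estimate. This combination is borrowed from the homogenization of reversible media \cite{GO}; see also \cite{GT} for balanced environments. In those works the Green function is controlled with the optimal exponent. Here the energy is weighted by the unknown invariant density, and we use that the very same weight appears in the influence of a site on this density. The invariance principle is then deduced from a criterion of F.~Rassoul-Agha and T.~Sepp\"al\"ainen \cite{RAS05}, which builds on \cite{MW}.

\section{Definitions and statement of the results}

Let $d\geq2$ and $\kappa>0$. The letter $e$ always denotes one of the $2d$ unit vectors of $\Z^d$. The set of environments is
$$\Omega=\Big\{(\omega(x,e))_{x,e}\ \Big|\ \omega(x,e)\geq\kappa\text{ and }\sum_e\omega(x,e)=1\text{ for all }x\in\Z^d\Big\}.$$
It is endowed with the shifts $\tau_x$ and with a probability $\bP$ under which the vectors $\omega(x,\cdot)$ are i.i.d. We write $\bE$ for the expectation and $\|\cdot\|_p$ for the norm of $L^p(\bP)$. Under $P^\omega_x$, $(X_n)_{n\geq0}$ is the Markov chain started at $x$ that jumps from $y$ to $y+e$ with probability $\omega(y,e)$. The local drift and the Green function are
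$$\delta(x)=\sum_e\omega(x,e)e,\qquad G(x,y)=\sum_{n\geq0}P^\omega_x(X_n=y).$$
We denote by $|\cdot|$ the supremum norm and by $B(x,r)$ its closed balls in $\Z^d$. We let $B_r=B(0,r)$ and $\F_r=\sigma(\omega(x,\cdot),\,x\in B_r)$.

We say that the walk is \emph{polynomially transient} if there is $\gamma\in(0,1]$ such that, for every $p<\infty$,
\begin{equation}\tag{G}\label{G}
\sup_{x\in\Z^d}\ (1+|x|)^{\gamma}\,\|G(0,x)\|_p<\infty.
\end{equation}

\paragraph{Invariant measure} The environment viewed from the particle is the Markov chain $(\tau_{X_n}\omega)_{n\geq0}$ on $\Omega$.

\begin{prop}\label{prop:inv}
Assume \eqref{G}. Then the environment viewed from the particle has an invariant probability of the form $\bQ=\pi\,\bP$. For every $p<\infty$, we have $\|\pi\|_p<\infty$ and
\begin{equation}\label{eq:local}
\big\|\pi-\bE[\pi\mid\F_r]\big\|_p\leq C_p\,r^{-\gamma/4}\qquad\text{for all }r\geq1.
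\end{equation}
\end{prop}

By Kozlov's theorem (Theorem 1.2 of \cite{BS}), an invariant probability that is absolutely continuous with respect to $\bP$ is unique, equivalent to $\bP$, and ergodic for the chain. Hence $X_n/n$ converges almost surely to $v=\bE_\bQ[\delta(0)]$.

\paragraph{Invariance principle} The main result is the following.

\begin{thm}\label{thm:clt}
Assume \eqref{G}. There is a deterministic positive definite matrix $\Sigma$ such that, for $\bP$-almost every $\omega$, the process
$$\Big(\frac{X_{\lfloor nt\rfloor}-ntv}{\sqrt n}\Big)_{t\geq0}$$
converges in law under $P_0^\omega$ to a Brownian motion with covariance $\Sigma$.
\end{thm}

The next statement has only explicit hypotheses, which bear on the law of a single site.

\begin{coroll}
Condition \eqref{G}, and hence the conclusions of Proposition~\ref{prop:inv} and Theorem~\ref{thm:clt}, hold in each of the following cases.
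\begin{enumerate}
\item For $i=1,2,3$, the probabilities $\omega(0,e_i)$ and $\omega(0,-e_i)$ are equal and deterministic.
\item For every $e$, the sum $\omega(0,e)+\omega(0,-e)$ is deterministic, and $\delta(0)$ almost surely belongs to a fixed linear subspace of codimension $3$.
\item There are $\eta>0$ and a nonzero linear map $A:\R^d\to\R^k$ such that, almost surely, $A\delta(0)=0$ and the matrix $S=\sum_e\omega(0,e)(Ae)(Ae)^{\mathsf T}$ has trace at least $2+\eta$ times its largest eigenvalue.
\end{enumerate}
\end{coroll}

\paragraph{Remark} The first case is the model of \cite{BSZ} with a centred projection and $k=3$. Nothing besides uniform ellipticity is required of the other $d-3$ directions, so the disorder may be arbitrarily strong and the speed may or may not be zero. In the second case the projection of the walk is in general not a Markov chain.

We expect \eqref{G} to hold for every law $\bP$ when $d\geq3$, but we do not prove this. In particular, the corollary provides non-balanced examples only when $d\geq4$. Dirichlet environments are not uniformly elliptic and are not covered.

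\section{Invariant measure. Proof of Proposition~\ref{prop:inv}}

Throughout this section and the next, \eqref{G} is assumed. The constants $c,C$ may depend on $\bP$ and on the exponents $p,M,\eps$ under consideration. They never depend on the parameters $\lambda,n,r,R,T$. For a function $f$ on $\Z^d$ we write
$$\nabla_ef(x)=f(x+e)-f(x),\qquad|\nabla f|^2=\sum_e(\nabla_ef)^2,\qquad Pf(x)=\sum_e\omega(x,e)f(x+e).$$

For $R\geq1$, let $g_R=\sup_{|z|\geq R}G(z,0)$. By \eqref{G} and translation invariance, $\bE[g_R^p]\leq CR^{d-\gamma p}$ for large $p$. Therefore, for all $p$ and $M$,
\begin{equation}\label{eq:gR}
\|g_R\|_p\leq CR^{-3\gamma/4},\qquad\bP(g_R>R^{-\gamma/2})\leq CR^{-M}.
\end{equation}

For $\lambda\in(0,\frac12]$, kill the walk with probability $\lambda$ before each step, and set
$$G_\lambda(x,y)=\sum_{n\geq0}(1-\lambda)^nP_x^\omega(X_n=y),\qquad\pi_\lambda(y)=\lambda\sum_xG_\lambda(x,y).$$
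The operator $G_\lambda$ is the inverse of $1-(1-\lambda)P$ on bounded functions. Translation invariance gives $\bE[\pi_\lambda(0)]=1$. Since at most $(2n+1)^d$ sites lead to $0$ in $n$ steps, $\pi_\lambda(0)$ is a bounded continuous function of $\omega$. Our aim is to bound its moments uniformly in $\lambda$.

For a bounded continuous function $f$ on $\Omega$, let $D_zf(\omega)$ be the supremum of $|f(\omega')-f(\omega)|$ over the environments $\omega'$ that differ from $\omega$ only at $z$. We use the Efron--Stein inequality and its $L^p$ version (Theorem 2 of \cite{BBLM}), applied conditionally on $\F_r$ in the second case: for $p\geq1$,
\begin{equation}\label{eq:ES}
\mathrm{Var}(f)\leq\sum_z\bE[(D_zf)^2],\qquad
\big\|f-\bE[f\mid\F_r]\big\|_{2p}^2\leq C\,\Big\|\sum_{|z|>r}(D_zf)^2\Big\|_p.
\end{equation}
These inequalities are usually stated for finitely many variables, and they extend to our setting by continuity of $f$.

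\begin{lemme}\label{lem:site}
Let $\omega'$ differ from $\omega$ only at $z$, and mark with a prime the quantities attached to $\omega'$. Then $\kappa^2G_\lambda(x,y)\leq G'_\lambda(x,y)\leq\kappa^{-2}G_\lambda(x,y)$ for all $x,y$. Moreover, if $b$ is bounded and $u=G_\lambda b$, then
$$|G'_\lambda b(x)-u(x)|\leq C\,G_\lambda(x,z)\,|\nabla u(z)|.$$
\end{lemme}

\begin{proof}
Decomposing the killed walk at its visits to $z$ gives
$$G_\lambda(x,y)=a+a'\,\frac{{\bf1}_{\{y=z\}}+\sum_e\omega(z,e)a_e}{\sum_e\omega(z,e)a'_e}.$$
Here $a$ is the mean number of visits to $y$ before hitting $z$, and $a'$ is the probability of hitting $z$. For an excursion from $z$ that tries to start in direction $e$, $a_e$ is the mean number of visits to $y$ before the return to $z$, and $a'_e$ is the probability of not returning. These numbers are nonnegative and do not depend on $\omega(z,\cdot)$. Since $\kappa\leq\omega'(z,e)/\omega(z,e)\leq\kappa^{-1}$, the first claim follows.

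For the second claim, the resolvent identity gives $G'_\lambda b-u=(1-\lambda)G'_\lambda(P'-P)u$. The function $(P'-P)u$ vanishes outside $z$, and at $z$ it equals $\sum_e(\omega'-\omega)(z,e)\nabla_eu(z)$.
\end{proof}

Let $g=G_\lambda(\cdot,0)$. Taking $b={\bf1}_{\{0\}}$ and summing over $x$, we get
\begin{equation}\label{eq:Dpi}
D_z\pi_\lambda(0)\leq C\,\pi_\lambda(z)\,|\nabla g(z)|.
\end{equation}
We have no pointwise information on $\nabla g$ beyond the size of $g$. However, the weight $\pi_\lambda$ in \eqref{eq:Dpi} is the one for which an energy estimate holds.

\begin{lemme}\label{lem:energy}
For every environment and every $t>0$,
$$\sum_{z\neq0:\ g(z)\leq t}\pi_\lambda(z)\,|\nabla g(z)|^2\leq C\,t\,\pi_\lambda(0).$$
\end{lemme}

\begin{proof}
The function $\Phi(s)=st/(s+t)$ is increasing and concave on $\R_+$, with $0\leq\Phi(s)\leq s$. Let $h=\Phi(g)-(1-\lambda)P\Phi(g)$. We have $g={\bf1}_{\{0\}}+(1-\lambda)Pg$, so that $h\geq0$ by Jensen's inequality.

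Let $z\neq0$ satisfy $g(z)\leq t$. Consider a random variable $\xi$ equal to $g(z+e)$ with probability $(1-\lambda)\omega(z,e)\geq\kappa/2$, and to $0$ with probability $\lambda$. Its mean is $g(z)$, hence $\xi\leq2t/\kappa$. On $[0,2t/\kappa]$ we have $\Phi''\leq-c/t$. Therefore
$$h(z)=\Phi(E\xi)-E\Phi(\xi)\geq\frac{c}{t}\,\mathrm{Var}(\xi)\geq\frac{c'}{t}\,|\nabla g(z)|^2.$$
Finally $G_\lambda h=\Phi(g)$, and thus
$$\sum_z\pi_\lambda(z)h(z)=\lambda\sum_x\Phi(g(x))\leq\lambda\sum_xg(x)=\pi_\lambda(0).\qedhere$$
\end{proof}

Let $A_R=B_{2R}\setminus B_R$ and $m_R=\max_{A_R}\pi_\lambda$. Note that $\|m_R\|_p\leq CR^{d/p}\|\pi_\lambda(0)\|_p$. Since $g\leq g_R$ on $A_R$, \eqref{eq:Dpi} and Lemma~\ref{lem:energy} give
\begin{equation}\label{eq:shell}
\sum_{z\in A_R}(D_z\pi_\lambda(0))^2\leq C\,g_R\,m_R\,\pi_\lambda(0).
\end{equation}
The right-hand side is quadratic in $\pi_\lambda$ and carries the small factor $g_R$, which will allow us to absorb it. The event that $g_R$ is not small is dealt with by a truncation.

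\begin{lemme}\label{lem:moments}
For every $p<\infty$, $\sup_\lambda\|\pi_\lambda(0)\|_p<\infty$.
\end{lemme}

\begin{proof}
We may assume $p\geq8d/\gamma$. Write $Z=\pi_\lambda(0)$. For $T\geq1$, let
$$r=T^{1/(4d)},\qquad f=\log(1+Z/T).$$

We first bound the effect of the sites outside $B_r$. By Lemma~\ref{lem:site}, a change at one site multiplies $T+Z$ by a factor in $[\kappa^2,\kappa^{-2}]$. Hence $D_zf\leq C$ and $D_zf\leq CD_zZ/(T+Z)$. With \eqref{eq:shell}, this gives
$$\sum_{z\in A_R}(D_zf)^2\leq C\min\Big(R^d,\ \frac{g_R\,m_R}{T}\Big).$$
We use the second bound when $g_R\leq R^{-\gamma/2}$, and the first one otherwise. By \eqref{eq:gR}, the $L^p$ norm of the left-hand side is at most $C(R^{-\gamma/4}\|Z\|_p/T+R^{-8d})$. Sum over $R=2^jr$, $j\geq0$, and apply \eqref{eq:ES} and Markov's inequality. With $\theta=\gamma p/(16d)$, we obtain
\begin{equation}\label{eq:far}
\bP\big(|f-\bE[f\mid\F_r]|>1\big)\leq C\big(T^{-p-\theta}\,\bE[Z^p]+T^{-2p}\big).
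\end{equation}

We now turn to the sites of $B_r$. Let $N$ be $\lambda$ times the sum, over $x\in\Z^d$, of the probability that the killed walk started at $x$ visits $B_r$. This variable is independent of $\F_r$. It is at most $\sum_{z\in B_r}\pi_\lambda(z)$, so $\bE[N]\leq CT^{1/4}$. The Markov property gives $Z\leq N\,G(0,0)$. Since $\log(1+st)\leq s+t$ for $s,t\geq0$,
$$\bE[f\mid\F_r]\leq CT^{-1/4}+T^{-1/2}\,\bE[G(0,0)\mid\F_r].$$
As $G(0,0)$ has moments of all orders, $\bP(\bE[f\mid\F_r]>1)\leq CT^{-2p}$.

If $Z>7T$, then $f>2$. Combining the last estimate with \eqref{eq:far}, we get
$$\bP(Z>7T)\leq C\big(T^{-p-\theta}\,\bE[Z^p]+T^{-2p}\big)\qquad\text{for all }T\geq1.$$
Multiply by $T^{p-1}$ and integrate over $[T_0,\infty)$. This yields
$$\bE[Z^p]\leq CT_0^p+CT_0^{-\theta}\,\bE[Z^p].$$
The variable $Z$ is bounded and $C$ does not depend on $\lambda$ or $T_0$. It suffices to choose $T_0$ such that $CT_0^{-\theta}\leq\frac12$.
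\end{proof}

We can now prove the proposition. For $p\geq2d/\gamma$, the estimates \eqref{eq:ES}, \eqref{eq:shell}, \eqref{eq:gR} and Lemma~\ref{lem:moments} give
$$\big\|\pi_\lambda(0)-\bE[\pi_\lambda(0)\mid\F_r]\big\|_{2p}^2\leq C\sum_{R=2^jr}\|g_R\|_{3p}\,\|m_R\|_{3p}\,\|\pi_\lambda(0)\|_{3p}\leq Cr^{-\gamma/2}.$$
Let $\pi$ be a weak limit point of $\pi_\lambda(0)$ in $L^2(\bP)$ as $\lambda\to0$. Then $\pi\geq0$ and $\bE[\pi]=1$. The moment bounds and the bound \eqref{eq:local} define closed convex subsets of $L^2(\bP)$, so they hold for $\pi$. Write $\pi(x)=\pi\circ\tau_x$. The identity $\pi_\lambda(x)=\lambda+(1-\lambda)\sum_e\pi_\lambda(x-e)\omega(x-e,e)$ becomes in the limit
\begin{equation}\label{eq:invariant}
\pi(x)=\sum_e\pi(x-e)\,\omega(x-e,e),
\end{equation}
which says that $\pi\,\bP$ is invariant. Proposition~\ref{prop:inv} is proved.

\section{Invariance principle. Proof of Theorem~\ref{thm:clt}}

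We shall use Theorem 2 of \cite{RAS05}. For walks with bounded steps it reads as follows. Suppose that $\bQ$ is invariant and ergodic for the environment viewed from the particle, and that for some $a>0$,
\begin{equation}\label{eq:mean}
\bE_\bQ\Big[\big|E_0^\omega[X_N]-Nv\big|^2\Big]\leq CN^{1-a}\qquad\text{for all }N\geq1.
\end{equation}
Then the invariance principle holds for $\bQ$-almost every $\omega$, with a deterministic and possibly degenerate covariance $\Sigma$. Since $\bQ$ is equivalent to $\bP$, it remains to prove \eqref{eq:mean} and the nondegeneracy of $\Sigma$.

The Efron--Stein inequality involves gradients under $\bP$, whereas the energy of the walk controls gradients under $\bQ$. We have no useful bound on the negative moments of $\pi$ with which to compare them. We show instead that the regions where $\pi$ is small can be surrounded.

\paragraph{Regions of small density} Two sites are called $*$-adjacent if they are at distance $1$ for the supremum norm. The proof of the next lemma is a renormalization with varying thresholds, a scheme which is standard in dependent percolation.

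\begin{lemme}\label{lem:perco}
There is $\pi_0>0$ such that, for every $M$, the probability that a $*$-path in $\{x:\pi(x)<\pi_0\}$ joins $0$ to the complement of $B_R$ is at most $CR^{-M}$.
\end{lemme}

\begin{proof}
Let $s$ be a large integer, to be fixed below. Set $L_k=20^ks$ and $\theta_k=\frac14+L_k^{-\gamma/8}$. Let $\pi^k(x)$ be the conditional expectation of $\pi(x)$ given the environment in $B(x,L_k)$. Let $\mathcal N_k$ be the event that
$$|\pi(x)-\pi^j(x)|>\tfrac12(\theta_k-\theta_{k+1})\quad\text{for some }x\in B_{50L_k}\text{ and }j\in\{k,k+1\}.$$
By \eqref{eq:local}, $\eps_k:=\bP(\mathcal N_k)\leq CL_k^{-M}$ for every $M$, with $C$ independent of $s$.

Call a site $y$ \emph{$k$-low} if $\pi^k\leq\theta_k$ on $B(y,s)$. Let $E_k(x)$ be the event that a $*$-path of $k$-low sites of $B(x,2L_k)$ joins $B(x,L_k)$ to a site at distance $2L_k$ from $x$. This event depends only on the environment in $B(x,4L_k)$. Let $q_k$ be its probability.

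On $E_{k+1}(0)\setminus\mathcal N_k$, the sites of the path are $k$-low. The path contains sites of norms $23L_k$ and $37L_k$. Choose points $x_1,x_2$ of $L_k\Z^d$ within distance $L_k$ of these two sites. Then $E_k(x_1)$ and $E_k(x_2)$ occur, and $|x_1-x_2|\geq12L_k$. The number of possible pairs is at most a constant $C_1=C_1(d)$. By independence,
\begin{equation}\label{eq:rec}
q_{k+1}\leq C_1q_k^2+\eps_k.
\end{equation}

On $E_0(0)\setminus\mathcal N_0$, for $s$ large, we have $\pi\leq\frac12$ on some ball $B(y,s)$ with $y\in B_{2s}$. This ball contains one of the cubes $sw+[0,s)^d$, $w\in B_3$. By the ergodic theorem, the average of $\pi$ over each of these cubes tends to $1$ in probability as $s\to\infty$. We may therefore fix $s$ such that $q_0\leq1/(2C_1)$ and $\eps_k\leq1/(4C_1)$ for all $k$.

By \eqref{eq:rec} and induction, $q_k\leq1/(2C_1)$ for all $k$. Hence $q_{k+1}\leq q_k/2+\eps_k$, and $q_k\to0$. For any $M$, \eqref{eq:rec} then gives $q_{k+1}\leq20^{-M-1}q_k+\eps_k$ for $k$ large. It follows that $q_k\leq CL_k^{-M}$.

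Let $\pi_0=\kappa^{ds}/4$. By \eqref{eq:invariant}, $\pi(x+e)\geq\kappa\pi(x)$ for all $x$ and $e$. Thus $\pi(y)<\pi_0$ implies $\pi\leq\frac14$ on $B(y,s)$. Outside $\mathcal N_k$, every such site $y$ of $B_{2L_k}$ is $k$-low. For $R\geq2L_k$, the probability in the statement is therefore at most $q_k+\eps_k$.
\end{proof}

A function $u(x)=u(x,\omega)$ is said to have a stationary gradient if $\nabla_eu(x,\omega)=\nabla_eu(0,\tau_x\omega)$ for all $x$ and $e$. Its energy is
$$\En(u)=\bE_\bQ\Big[\sum_e\omega(0,e)(\nabla_eu(0))^2\Big]\ \geq\ \kappa\,\bE\big[\pi\,|\nabla u(0)|^2\big].$$

\begin{lemme}\label{lem:weight}
Let $\eps>0$ and $n\geq1$. If $u$ has a stationary gradient and $|\nabla_eu|\leq5n$ for all $e$, then
$$\bE\big[|\nabla u(0)|^2\big]\leq Cn^\eps\Big(\En(u)+\bE\big[(Pu-u)(0)^2\big]\Big)+\frac Cn.$$
\end{lemme}

\begin{proof}
Let $\mathcal C$ be the union of $B_1$ and of the $*$-connected components of $\{\pi<\pi_0\}$ that meet $B_2$. This set is $*$-connected, and it is almost surely finite by Lemma~\ref{lem:perco}. Let $\partial\mathcal C$ be the set of sites outside $\mathcal C$ that are $*$-adjacent to $\mathcal C$ and are joined to infinity by a nearest neighbour path avoiding $\mathcal C$. By construction, $\pi\geq\pi_0$ on $\partial\mathcal C$. By Lemma 2.23 of \cite{Kesten} (see also \cite{Timar}), this exterior boundary of a finite $*$-connected set is connected by nearest neighbour paths.

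Let $m=\lceil n^{\eps/(2d+2)}\rceil$. Let $\mathcal G$ be the event that $\mathcal C\subset B_{m-1}$ and $G(y,y)\leq m$ for all $y\in B_m$. By Lemma~\ref{lem:perco} and \eqref{G}, $\bP(\mathcal G^c)\leq Cn^{-3}$. The event $\mathcal G^c$ thus contributes at most $C/n$ to the left-hand side.

On $\mathcal G$, a walk started at $x\in B_1$ visits $\partial\mathcal C$ before it leaves $B_m$. If $H$ is the hitting time of $\partial\mathcal C$, optional stopping gives
$$u(x)=E_x^\omega[u(X_H)]-E^\omega_x\Big[\sum_{t<H}(Pu-u)(X_t)\Big].$$
Since $\partial\mathcal C$ is connected, the oscillation of $u$ on it is at most $\sum_{y\in\partial\mathcal C}|\nabla u(y)|$. Using also $G(x,y)\leq G(y,y)\leq m$, we obtain on $\mathcal G$
$$|\nabla u(0)|\leq C\sum_{y\in B_m}\Big(\sqrt{\pi(y)}\,|\nabla u(y)|+m\,|(Pu-u)(y)|\Big).$$
We conclude by the Cauchy--Schwarz inequality and stationarity, since $m^{2d+2}\leq Cn^\eps$.
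\end{proof}

\paragraph{The corrector} Fix $\ell\in\R^d$ of Euclidean norm $1$, and let $b(x)=\ell\cdot(\delta(x)-v)$. For $n\in\{2,4,8,\ldots\}$, define
$$\chi_n=G_{1/n}b,\qquad\sigma_n^2=\bE_\bQ[\chi_n(0)^2].$$
Then $\chi_n$ is stationary, $|\chi_n|\leq2n$, and
\begin{equation}\label{eq:chi}
\chi_n-P\chi_n=b-\tfrac1nP\chi_n.
\end{equation}
In particular $|P\chi_n-\chi_n|\leq4$. Since $\bQ$ is invariant and $\bE_\bQ[b(0)]=0$, we also have $\bE_\bQ[\chi_n(0)]=0$. From now on $a=\gamma/(16d)$.

\begin{lemme}\label{lem:variance}
We have $\sigma_n^2+\bE[\chi_n(0)^2]\leq Cn^{1-a}\big(1+\En(\chi_n)\big)$.
\end{lemme}

\begin{proof}
Write $\lambda=1/n$ and $\chi=\chi_n$. We shall use twice the following truncation. If $W\geq0$ satisfies $\|W\|_p\leq C_pw$ for all $p$, and if $0\leq Z\leq Cn^2$, then splitting according to whether $W\leq wn^a$ gives
\begin{equation}\label{eq:trunc}
\bE[WZ]\leq Cw\big(n^a\,\bE[Z]+1\big).
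\end{equation}

A change of the environment at $z$ modifies $b$ only at $z$. By Lemma~\ref{lem:site},
$$D_z\chi(0)\leq C\,G_\lambda(0,z)\big(1+|\nabla\chi(z)|\big).$$
The Efron--Stein inequality and translation invariance then give
$$\mathrm{Var}(\chi(0))\leq C\,\bE\big[W\,(1+|\nabla\chi(0)|^2)\big],\qquad\text{where }W=\sum_xG_\lambda(x,0)^2.$$
Let $r=n^{1/(2d)}$. Separating the sites of $B_r$ from the others, we get
$$W\leq Cr^d\,G(0,0)^2+g_r\,n\,\pi_\lambda(0).$$
By \eqref{G}, \eqref{eq:gR} and Lemma~\ref{lem:moments}, $\|W\|_p\leq Cn^{1-4a}$ for every $p$. Applying \eqref{eq:trunc}, and then Lemma~\ref{lem:weight} with $\eps=a$, we find
$$\mathrm{Var}(\chi(0))\leq Cn^{1-3a}\big(1+\bE[|\nabla\chi(0)|^2]\big)\leq Cn^{1-2a}\big(1+\En(\chi)\big).$$

Since $\chi(0)$ is centred under $\bQ$,
$$\sigma_n^2+\bE[\chi(0)]^2=\bE\big[\pi\,(\chi(0)-\bE[\chi(0)])^2\big].$$
By \eqref{eq:trunc} with $W=\pi$, the right-hand side is at most $C(n^a\,\mathrm{Var}(\chi(0))+1)$. The lemma follows.
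\end{proof}

We next show that the energy stays bounded, by the dyadic comparison of resolvents used in \cite{MW}. For a bounded stationary function $u$, the invariance of $\bQ$ gives $\En(u)=2\,\bE_\bQ[u(0)\,(u-Pu)(0)]$, and $P$ is a contraction of $L^2(\bQ)$. Take $u=\chi_{2n}-\chi_n$. By \eqref{eq:chi}, $u-Pu=\frac1nP\chi_n-\frac1{2n}P\chi_{2n}$. Hence
\begin{equation}\label{eq:dyadic}
\En(\chi_{2n}-\chi_n)\leq\frac2n\,(\sigma_n+\sigma_{2n})^2.
\end{equation}
Let $y_n=1+\En(\chi_n)^{1/2}$. Since $\En^{1/2}$ is a seminorm, \eqref{eq:dyadic} and Lemma~\ref{lem:variance} yield
$$y_{2n}\leq y_n+Cn^{-a/2}(y_n+y_{2n}).$$
Each $y_n$ is finite, and $n^{-a/2}$ is summable over the powers of $2$. The sequence $(y_n)$ is therefore bounded. Going back to Lemma~\ref{lem:variance} and \eqref{eq:dyadic}, we get
\begin{equation}\label{eq:final}
\sigma_n^2+\bE[\chi_n(0)^2]\leq Cn^{1-a},\qquad\En(\chi_{2n}-\chi_n)\leq Cn^{-a}.
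\end{equation}

Given $N\geq2$, choose a power of two $n$ in $[N,2N)$. By \eqref{eq:chi},
$$\ell\cdot\big(E_0^\omega[X_N]-Nv\big)=\sum_{t=0}^{N-1}P^tb(0)=\chi_n(0)-P^N\chi_n(0)+\frac1n\sum_{t=1}^NP^t\chi_n(0).$$
The norm of the right-hand side in $L^2(\bQ)$ is at most $3\sigma_n$. Letting $\ell$ run over the canonical basis, we obtain \eqref{eq:mean}, and hence the invariance principle.

\paragraph{Nondegeneracy} Under the law $\int P_0^\omega\,d\bQ(\omega)$, the sequence $(\tau_{X_t}\omega,X_{t+1}-X_t)_{t\geq0}$ is stationary and ergodic. By \eqref{eq:chi}, the variables
$$H^n_t=\ell\cdot(X_{t+1}-X_t-v)+\chi_n(X_{t+1})-\chi_n(X_t)-\tfrac1nP\chi_n(X_t)$$
are martingale differences. By \eqref{eq:final}, they converge in $L^2$ as $n\to\infty$, at rate $n^{-a/2}$, to stationary ergodic martingale differences $H_t$. The sum $\sum_{t<n}H_t^n$ is within $3\sigma_n$ of $\ell\cdot(X_n-nv)$ in $L^2$. By orthogonality, it is also within $Cn^{(1-a)/2}$ of $\sum_{t<n}H_t$. The martingale central limit theorem shows that $\ell\cdot\Sigma\ell$ is the second moment of $H_0$.

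Suppose that $\ell\cdot\Sigma\ell=0$. Then $H_0=0$, so that
\begin{equation}\label{eq:degenerate}
\bE_\bQ\Big[\sum_e\omega(0,e)\big(\ell\cdot(e-v)+\nabla_e\chi_n(0)\big)^2\Big]\leq Cn^{-a}.
\end{equation}
In particular $\nabla_e\chi_n(0)\to\ell\cdot(v-e)$ in $\bP$-probability, for every $e$. Since $\nabla_e\chi_n(0)+\nabla_{-e}\chi_n(e)=0$, this forces $\ell\cdot v=0$.

Consider then $u_n(x)=\ell\cdot x+\chi_n(x)$. By \eqref{eq:degenerate}, $\En(u_n)\leq Cn^{-a}$. By \eqref{eq:chi}, $Pu_n-u_n=\frac1nP\chi_n$, whose second moment under $\bP$ is at most $C/n$ by \eqref{eq:final}. Lemma~\ref{lem:weight} with $\eps=a/2$ gives $\bE[|\nabla u_n(0)|^2]\to0$. But $\chi_n$ is stationary, so $\bE[\nabla_eu_n(0)]=\ell\cdot e$ for every $e$ and $n$. This contradicts $\ell\neq0$, and Theorem~\ref{thm:clt} is proved.

\section{Martingale projections. Proof of the Corollary}

In the first two cases, there is a linear map $A_0$ of $\R^d$ onto $\R^3$ such that $A_0\delta(0)=0$ almost surely and the matrix $S_0=\sum_e\omega(0,e)(A_0e)(A_0e)^{\mathsf T}$ is deterministic. This matrix is positive definite by ellipticity. For $A=S_0^{-1/2}A_0$, the matrix $S$ is the identity of $\R^3$. These two cases are thus contained in the third one, with $\eta=1$.

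For the third case we use a Lyapunov function; the trace condition is the one that appears in \cite{PPS}. Let $\beta=\eta/2$. For $z\in\R^k$, let $\rho(z)=(K+\|z\|^2)^{1/2}$, where $\|\cdot\|$ is the Euclidean norm and $K\geq1$, and let $f=\rho^{-\beta}$. The Hessian matrix of $f$ is
$$-\beta\rho^{-\beta-2}I+\beta(\beta+2)\rho^{-\beta-4}zz^{\mathsf T}.$$
Let $S$ be the matrix of the statement at a site $y$, and let $\mu$ be its largest eigenvalue. By ellipticity, $\mu\geq\kappa\max_e\|Ae\|^2>0$. Since $A\delta(y)=0$, Taylor's formula gives, almost surely and for all $z$,
\begin{align*}
\sum_e\omega(y,e)f(z+Ae)-f(z)&\leq-\frac\beta2\big(\mathrm{tr}\,S-(\beta+2)\mu\big)\rho(z)^{-\beta-2}+C\rho(z)^{-\beta-3}\\
&\leq-c\,f(z)^{1+2/\beta},
\end{align*}
provided $K$ is large enough.

Fix $x\in\Z^d$, and let $F_t=f(A(X_t-x))$ and $m_t=E_0^\omega[F_t]$. By the previous inequality and Jensen's inequality,
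$$m_{t+1}\leq m_t-c\,E^\omega_0\big[F_t^{1+2/\beta}\big]\leq m_t-c\,m_t^{1+2/\beta}.$$
As $m_0\leq1$, this implies $m_t\leq C(1+t)^{-\beta/2}$, uniformly in $x$ and $\omega$. On the event $\{X_t=x\}$ we have $F_t=K^{-\beta/2}$, so the first inequality also gives $P_0^\omega(X_t=x)\leq C(m_t-m_{t+1})$. The walk cannot reach $x$ before time $|x|$. Summing over $t\geq|x|$, we obtain, almost surely,
$$G(0,x)\leq C\,m_{|x|}\leq C(1+|x|)^{-\eta/4}.$$
Thus \eqref{G} holds with $\gamma=\min(1,\eta/4)$, and the corollary follows.

\end{document}
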